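\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\cc}{\mathbf C}
\newcommand{\rr}{\mathbf R}
\newcommand{\ov}{\overline}
\newcommand{\pd}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\var}{\varphi}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}

\title[Smoothness without conditions on the Levi form]
{Smoothness of CR equivalences and pseudoholomorphic maps without conditions on the Levi form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M,M'$ be compact smooth CR submanifolds of Stein manifolds, of the same CR dimension and of any codimension. Assume that $M$ is minimal. Then every bi-Lipschitz CR homeomorphism from $M$ onto $M'$ is a $\mathcal C^\infty$ diffeomorphism. No convexity, nondegeneracy or finite type condition is needed. We also prove that a pseudoholomorphic $\mathcal C^{1+\alpha}$ diffeomorphism between the closures of smoothly bounded almost complex domains is smooth, provided there is a strictly plurisubharmonic function near the boundary of the target. Both results follow from a local maximum principle for the singular set of the map.
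\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

Throughout the paper, smooth means $\mathcal C^\infty$. Our first result concerns CR manifolds of arbitrary codimension.

\begin{thm}\label{thmcr}
Let $M,M'$ be compact smooth CR submanifolds of Stein manifolds, of the same CR dimension. Assume that $M$ is minimal at every point. Then every bi-Lipschitz CR homeomorphism $F\colon M\to M'$ is a smooth diffeomorphism.
\end{thm}

In particular, every $\mathcal C^1$ CR diffeomorphism between such manifolds is smooth. The manifolds may contain complex curves, and their Levi forms may change rank and signature in any way. Minimality is used only to extend $F$ to a wedge at each point. Our second result does not require integrability.

\begin{thm}\label{thmac}
Let $\Om,\Om'$ be relatively compact domains with smooth boundaries in smooth almost complex manifolds. Assume that there is a smooth strictly plurisubharmonic function in a neighborhood of $\pd\Om'$. Let $0<\alpha<1$, and let $F\colon\ov\Om\to\ov{\Om'}$ be a $\mathcal C^{1+\alpha}$ diffeomorphism which is pseudoholomorphic on $\Om$. Then $F\in\mathcal C^\infty(\ov\Om)$.
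\end{thm}

Both theorems come from one local statement. Let $M'$ be a generic submanifold of an almost complex manifold $X'$. Let $\mathcal N_q$ be the null space of its vector-valued Levi form at $q$; see \eqref{null}. The Levi form of a real function $\var$ is $\mathcal L\var(v)=-d\pd\var(v,\ov v)$, where $v$ has type $(1,0)$. In $\cc^N$ this is the complex Hessian.

\begin{thm}\label{thmloc}
Let $M'$ be a smooth generic submanifold of a smooth almost complex manifold $X'$. Let $F\colon M\to M'$ and $q=F(p)$. Suppose that one of the following holds.
\begin{enumerate}
\item[(I)] $X'=\cc^N$, and $M$ is a smooth CR manifold with the same CR dimension as $M'$. The map $F$ is a bi-Lipschitz CR homeomorphism. The wave front sets at $p$ of its $N$ components lie in one closed convex cone that contains no line.
\item[(II)] $M'$ is a hypersurface, and $M$ is a smooth open piece of the boundary of a domain $\Om$ in a smooth almost complex manifold. The map $F$ is defined and of class $\mathcal C^{1+\alpha}$ on $\Om\cup M$, it is pseudoholomorphic on $\Om$, and $dF_p$ is invertible.
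\end{enumerate}
Let $\var$ be a smooth real function near $q$ with $\mathcal L\var>0$ on $\mathcal N_q\setminus\{0\}$. Assume that $F$ is smooth near each $x\in M$ which is close to $p$ and satisfies $\var(F(x))>\var(q)$. Then $F$ is smooth near $p$.
\end{thm}

In case (II), smoothness near a point refers to $\Om\cup M$. Let $S\subset M$ be the closed set of points near which $F$ is not smooth. By the theorem, a strictly plurisubharmonic function cannot have a local maximum on $F(S)$. Thus $F(S)$ obeys the same maximum principle as a complex curve. Theorem~\ref{thmac} follows at once, since a nonempty compact $S$ would contain a maximum point of $\var\circ F$. Theorem~\ref{thmcr} is deduced in section~\ref{sec4}. Examples~\ref{ex1} and~\ref{ex2} show that the plurisubharmonic function, compactness and minimality cannot simply be omitted.

Let us recall earlier work. Fefferman~\cite{Fe} proved that biholomorphisms between smooth bounded strictly pseudoconvex domains extend smoothly. The approach by reflection is due to Nirenberg--Webster--Yang~\cite{NWY} and Pinchuk--Khasanov~\cite{PK}. It was carried to higher codimension by Tumanov~\cite{Tu2}, and to finitely nondegenerate maps by Lamel~\cite{La} and Berhanu--Xiao~\cite{BX}. A wave front condition as in (I) appears in~\cite{BX}. For smoothness on dense open sets see~\cite{BX} and Lamel--Mir~\cite{LM}. Strictly pseudoconvex almost complex domains were treated by Coupet--Gaussier--Sukhov~\cite{CGS} and Gaussier--Sukhov~\cite{GS}. Each of these results depends on some nondegeneracy.

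The method of Bell--Ligocka~\cite{BL} and Bell~\cite{Be} allows degenerate boundaries in $\cc^N$. It needs global regularity of the Bergman projection, which can fail (Barrett~\cite{Ba}, Christ~\cite{Ch}). For bounded domains with real-analytic boundaries, see the recent theorem of Edigarian~\cite{Ed}. To our knowledge, Theorems~\ref{thmcr}--\ref{thmloc} are not in the literature.

Our starting point is the theorem of Bertrand--Gong--Rosay~\cite{BGR} on common boundary values for two-sided complex structures, which also has no convexity assumption. There, each side gives decay of the Fourier transform on one ray, and the two rays are opposite. For a map, the two sides are supplied by $F$ and $\ov F$. Following Webster~\cite{We}, we also use the lift of $F$ to complex tangent spaces. When the Levi form degenerates, the two-sided argument does not give smoothness. It shows instead that the part of $F$ of frequency $2^j$ is complex tangent and Levi-null, up to a relative error $2^{-j}$. This is just enough to cancel the Levi term in the Morrey--Kohn--H\"ormander identity, whatever its sign. The Hessian of a weight then dominates that identity, as in Kohn's work~\cite{Ko}. Our weight has the sign opposite to Kohn's, and its size grows like the logarithm of the frequency.

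We have not been able to remove the initial regularity of $F$. This leaves two problems. The second contains the classical question of extending Fefferman's theorem to all smooth bounded domains in $\cc^N$, which we do not settle.

\medskip
\noindent{\bf Problem A.} {\it Does Theorem~\ref{thmcr} hold for every homeomorphism $F$ such that $F$ and $F^{-1}$ are CR?}

\smallskip
\noindent{\bf Problem B.} {\it Does Theorem~\ref{thmac} hold for every pseudoholomorphic diffeomorphism from $\Om$ onto $\Om'$?}

\section{Dyadic estimates with a variable exponent}\label{sec2}

This section contains the real analysis that we need. The estimates are variants of those in Bony's paradifferential calculus~\cite{Bo}. The norms are of the kind studied in~\cite{DHR}.

Fix a real even $\phi\in\mathcal C_0^\infty(\rr^m)$ which equals $1$ for $|\xi|\leq1$ and $0$ for $|\xi|\geq2$. Put $S_j=\phi(2^{-j}D)$, $\Delta_0=S_0$, and $\Delta_j=S_j-S_{j-1}$. A {\it dyadic multiplier} is a sequence $Q_j=\psi(2^{-j}D)$ with symbol $\psi\in\mathcal C_0^\infty(\rr^m\setminus\{0\})$.

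Let $\mu$ be a bounded real Lipschitz function on $\rr^m$. For a function $g$, and for a bounded vector-valued function $U$ which is constant outside a compact set, put
$$
\|g\|_j=\|2^{j\mu}g\|_{L^2},\qquad [U]_j=1+\max_{0\leq k\leq j}\|U-S_kU\|_k .
$$
Constants may depend on $\mu$, on the symbols, and on the fixed functions $U,\Psi,\Phi,c,b,f$ below. They never depend on $j$, $k$ or $g$.

\begin{lemma}\label{dy}
Let $Q_j$ be a dyadic multiplier. Let $c$ be Lipschitz and constant outside a compact set.
\begin{enumerate}
\item[(a)] Let $k\geq j$, and let $\theta\geq0$ have finite moments of all orders. An operator whose kernel is bounded by $2^{km}\theta(2^k(x-x'))$ has norm at most $C$ for $\|\cdot\|_j$. In particular $\|Q_jU\|_j\leq C[U]_j$, and
$$
\|[Q_k,c]g\|_j\leq C2^{-k}\|g\|_j,\qquad \|[Q_k,c]\pd_rg\|_j\leq C\|g\|_j.
$$
The last two estimates also hold for $S_k$.
\item[(b)] If $\Psi$ is smooth and $\Psi(x,U(x))$ is constant outside a compact set, then $[\Psi(x,U)]_j\leq C[U]_j$.
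\item[(c)] There is a dyadic multiplier $\tilde Q_j$ such that, for bounded $b$ with compact support,
$$
\|[Q_j,c]b\|_j\leq C[c]_j+C2^{-j}\|\tilde Q_jb\|_j.
$$
\item[(d)] If $f$ is a real Lipschitz map with compact support and $\Phi$ is smooth, then
$$
\|Q_j\Phi(f)-d\Phi(f)Q_jf\|_j\leq C2^{-j}[f]_j.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to consider large $j$. Let $\mu_0=\sup|\mu|$.

(a). If $|x-x'|\leq2^{-j/2}$, then $j|\mu(x)-\mu(x')|\leq C$. Otherwise $2^j\leq(2^j|x-x'|)^2$. Hence
$$
2^{j\mu(x)}\leq C2^{j\mu(x')}(1+2^k|x-x'|)^{4\mu_0},
$$
and Young's inequality gives the first assertion. For a fixed large $h$ we have $Q_jU=Q_j(U-S_{j-h}U)$, which gives the second. The kernel of a commutator contains the factor $c(x')-c(x)$. This gives the other estimates, after an integration by parts when $\pd_r$ is present.

(b). Subtracting constants and cutting off, we may assume that $U$ and $\Psi$ have compact support. Let $G=\Psi(x,S_jU)$. Then $|\Psi(x,U)-G|\leq C|U-S_jU|$. Fix an integer $K>\mu_0$. The operator $1-S_j$ is a sum of terms $2^{-jK}T\pd^\beta$, with $|\beta|=K$ and $T$ as in (a). Thus it suffices to show that $\|\nabla^KG\|_j\leq C2^{jK}[U]_j$.

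The term of $\nabla^KG$ in which $S_jU$ is not differentiated has norm $O(2^{j\mu_0})$. Each other term is bounded by a product of derivatives of $S_jU$ of total order at most $K$. Expand each factor by $S_j=\sum_{l\leq j}\Delta_l$. Keep a factor with the largest index $l$, and estimate the others in the supremum norm. The product is then at most
$$
C\sum_{l\leq j}\ \sum_{1\leq k\leq K}2^{l(K-k)}|\nabla^k\Delta_lU|.
$$
By (a), its norm is at most $C\sum_{l\leq j}2^{lK}2^{(j-l)\mu_0}[U]_l\leq C2^{jK}[U]_j$.

(c). Let $c^\flat=S_{j-h}c$, with $h$ fixed and large. Since $b$ and $Q_jb$ are bounded, $\|[Q_j,c-c^\flat]b\|_j\leq C[c]_j$. The supports of the Fourier transforms show that $[Q_j,c^\flat]b=[Q_j,c^\flat]\tilde Q_jb$ for a suitable $\tilde Q_j$. The functions $c^\flat$ are uniformly Lipschitz, so the commutator estimate in (a) applies to them.

(d). Write $Q_j=2^{-j}\sum_rQ_j^r\pd_r$ with dyadic multipliers $Q_j^r$. The difference to be estimated equals $2^{-j}\sum_r[Q_j^r,d\Phi(f)]\pd_rf$. Apply (c), (b) and (a).
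\end{proof}

The next lemma converts a small factor into a gain of derivatives.

\begin{lemma}\label{boot}
Let $U$ be H\"older continuous with compact support. Suppose that $\|\Delta_jU\|_j\leq\epsilon_j[U]_j$ with $\epsilon_j\to0$. Then $[U]_j=O(2^j)$. Hence the derivatives of $U$ of order at most $s$ are in $L^2$ on $\{\mu>s+2\}$. The same holds for a uniformly H\"older family $U(\cdot,y)$ with supports in a fixed compact set, if every norm is replaced by its supremum over $y$.
\end{lemma}

\begin{proof}
Let $\alpha\leq1$ be a H\"older exponent of $U$, and let $a_j=[U]_j$. For $\beta>0$, we treat the sets $\{\mu\leq\beta\}$ and $\{\mu>\beta\}$ separately and obtain
\begin{equation}\label{tail}
\|U-S_jU\|_j\leq C2^{j(\beta-\alpha)}+\sum_{k>j}2^{-(k-j)\beta}\epsilon_ka_k.
\end{equation}
The number $\gamma=\limsup j^{-1}\log_2a_j$ is finite. Suppose that $\gamma>0$, and put $\delta=\min(\alpha,\gamma)/4$. Since $a_j$ is nondecreasing, there are arbitrarily large $j_0$ with $a_{j_0}\geq2^{j_0(\gamma-\delta)}$ and $a_{j_0}>a_{j_0-1}$. Let $j$ maximize $2^{-k(\gamma+\delta)}a_k$ over $k\geq j_0$. Then
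$$
a_j>a_{j-1},\qquad a_j\geq2^{j(\gamma-\delta)},\qquad a_k\leq2^{(k-j)(\gamma+\delta)}a_j\quad(k>j).
$$
The first inequality shows that $a_j=1+\|U-S_jU\|_j$. So \eqref{tail} with $\beta=\gamma+\alpha/2$ yields
$$
a_j\leq1+C2^{j(\gamma-\alpha/2)}+o(1)a_j=o(a_j).
$$
This is impossible. Thus $\gamma=0$. The assertion on derivatives follows by summing $\|\nabla^s\Delta_jU\|_j\leq C2^{js}[U]_j$. The proof for a family is identical.
\end{proof}

\section{A weighted estimate on the target}\label{sec3}

In this section we reduce both cases of Theorem~\ref{thmloc} to one-sided estimates for $F$ and for the complex tangent spaces along $F$.

Let $\dim_\rr X'=2N$, and let $n$ be the CR dimension of $M'$. Thus $m=N+n$ is the dimension of $M$ and $M'$. Let $\rho^\nu$, $n<\nu\leq N$, be real defining functions of $M'$ near $q$. Complete the forms $\om^\nu=i\pd\rho^\nu$ to a smooth basis $\om^1,\dots,\om^N$ of $(1,0)$-forms, with dual basis $L_1,\dots,L_N$. The fields $L_1,\dots,L_n$ are tangent to $M'$. Put
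$$
\la^h_{k\ov l}=d\om^h(L_k,\ov L_l),\qquad 1\leq h,k,l\leq N.
$$
For $v\in\cc^n$ we define
\begin{equation}\label{null}
\la v=\Bigl(\sum_{k\leq n}\la^\nu_{k\ov l}v^k\Bigr)_{\nu>n,\ l\leq n},\qquad
\mathcal N_q=\Bigl\{\sum_{k\leq n}v^kL_k(q)\colon\la(q)v=0\Bigr\}.
\end{equation}
We have
\begin{equation}\label{real}
\om^\nu-\ov{\om^\nu}=i\,d\rho^\nu,\qquad
\ov{\la^\nu_{k\ov l}}=-\la^\nu_{l\ov k}\ \text{ on $M'$}\quad(k,l\leq n<\nu).
\end{equation}
The second identity holds because, by the first, $\om^\nu$ is real on $TM'$.

\begin{lemma}\label{mkh}
Suppose that $\mathcal L\var>0$ on $\mathcal N_q\setminus\{0\}$. Let $t\geq0$, and let $\|\cdot\|$ be the $L^2$ norm on $M'$ with weight $e^{t\var}$. For Lipschitz $X\colon M'\to\cc^n$ supported in a fixed small neighborhood of $q$,
$$
t\|X\|^2\leq C\Bigl(\sum_{l\leq n}\|\ov L_lX\|^2+\|X\|^2+\|\nabla(\la X)\|^2+t\|\la X\|^2\Bigr).
$$
Here $C$ is independent of $t$ and $X$.
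\end{lemma}

\begin{proof}
By approximation we may assume that $X$ is smooth. In this proof $h,k,l\leq n$. The adjoint of $\ov L_k$ is $-\delta_k$, where $\delta_k=L_k+tL_k\var+c_k$ and the smooth function $c_k$ is independent of $t$. Two integrations by parts give
\begin{equation}\label{id}
\Bigl\|\sum_k\delta_kX^k\Bigr\|^2=\sum_{k,l}\langle\ov L_lX^k,\ov L_kX^l\rangle
+\sum_{k,l}\langle[\delta_k,\ov L_l]X^k,X^l\rangle .
\end{equation}
Choose real fields $T_\nu$ on $M'$ dual to the $\om^\nu$, and write
$$
[L_k,\ov L_l]=-\sum_\nu\la^\nu_{k\ov l}T_\nu+\sum_h(b_{kl}^hL_h+\tilde b_{kl}^h\ov L_h).
$$
With $\var_{k\ov l}=\ov L_lL_k\var+\sum_hb^h_{kl}L_h\var$, we get
$$
[\delta_k,\ov L_l]=-t\var_{k\ov l}-\sum_\nu\la^\nu_{k\ov l}T_\nu+\sum_h(b^h_{kl}\delta_h+\tilde b^h_{kl}\ov L_h)+c_{kl},
$$
where $c_{kl}$ is independent of $t$. Insert this in \eqref{id}. Move $\delta_h$ to the other factor, and move $\la^\nu_{k\ov l}$ inside $T_\nu$. Since the left side of \eqref{id} is nonnegative,
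$$
t\RE\sum_{k,l}\langle\var_{k\ov l}X^k,X^l\rangle\leq C\Bigl(\sum_l\|\ov L_lX\|^2+\|X\|^2+\|\nabla(\la X)\|^2\Bigr).
$$
Now $-d\pd\var(L_k,\ov L_l)=\var_{k\ov l}-\sum_\nu\la^\nu_{k\ov l}\,\pd\var(T_\nu)$. So the form with coefficients $\var_{k\ov l}$ equals $\mathcal L\var$ on $\mathcal N_q$. By compactness of the unit sphere, there is a constant $C$ such that near $q$
$$
\RE\sum\var_{k\ov l}v^k\ov{v^l}+C|\la v|^2\geq|v|^2/C,\qquad v\in\cc^n.
$$
The lemma follows.
\end{proof}

We next localize. Assume the hypotheses of Theorem~\ref{thmloc}. Take coordinates $x\in\rr^m$ on $M$ centered at $p$, and real coordinates on $X'$ which identify a neighborhood of $q$ with a ball about $0$ in $\rr^{2N}$. Let $Y_1,\dots,Y_n$ be a smooth basis of the $(0,1)$ fields tangent to $M$. Then
\begin{equation}\label{cr}
\om^k(F)\,Y_aF=0,\qquad k\leq N,\ a\leq n.
\end{equation}
Subtract from $\var$ a constant and a small multiple of the squared distance to $q$. We may then assume that $\var(q)=0$, and that $\var\circ F<0$ on $S\setminus\{p\}$ near $p$.

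Choose cutoff functions $\chi,\chi_0$ with values in $[0,1]$ and small supports, such that $\chi=1$ near $0$ and $\chi_0=1$ near $\supp\chi$. There is $c_0>0$ such that $\var\circ F\leq-2c_0$ on the compact set
$$
S_0=S\cap\supp\chi_0\cap\supp(1-\chi).
$$
Fix $\kappa>1/c_0$, and let $\mu$ be a bounded Lipschitz function on $\rr^m$ with
\begin{equation}\label{mu}
\mu=\kappa(\var\circ F+c_0)\quad\text{on $\supp\chi_0$}.
\end{equation}
Then $\mu<-1$ on $S_0$. Also $\mu>\kappa c_0/2$ on a neighborhood of $0$ which is independent of $\kappa$. From now on, constants may depend on $\kappa$.

Put $f=\chi_0F$. Smooth coefficients are extended from a neighborhood of $\supp\chi_0$ so as to be constant outside a compact set. We call a bounded function $e$ with compact support {\it negligible} if $\mu<-1$ on its singular support. Such an $e$ is the sum of a test function and a bounded function supported in $\{\mu<-1\}$. Therefore
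\begin{equation}\label{negl}
\|e-S_je\|_j+\|Q_je\|_j\leq C2^{-j}.
\end{equation}
The identities for $F$ used below hold for $f$ up to negligible functions, because the errors have singular support in $S_0$. The part of $\supp(1-\chi)$ on which $\mu\geq-1$ has positive distance from the singular support of $f$. Thus we also have
\begin{equation}\label{out}
\|(1-\chi)\Delta_jf\|_j\leq C2^{-j}.
\end{equation}

Write $Y_a=\sum_rb_{ar}\pd_r$. For a dyadic multiplier $Q_j$,
$$
Y_a\bigl(\om^k(f)Q_jf\bigr)=Q_j\bigl(\om^k(f)Y_af\bigr)-\sum_r[Q_j,b_{ar}\om^k(f)]\pd_rf+O(|Q_jf|).
$$
By \eqref{cr}, \eqref{negl} and Lemma~\ref{dy}, we obtain
\begin{equation}\label{crj}
\|Y_a(\om^k(f)Q_jf)\|_j\leq C[f]_j.
\end{equation}

Let $\Gamma\subset\rr^m$ be a closed cone with $\Gamma\cap(-\Gamma)=\{0\}$. Let $E_j$ be numbers with $[f]_j\leq CE_j$. We say that a smooth complex $1$-form $\beta$ on $X'$ is {\it one-sided} if
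\begin{equation}\label{one}
\|\chi\,\beta(F)Q_jf\|_j\leq C2^{-j}E_j
\end{equation}
for each dyadic multiplier whose symbol is supported off $\Gamma$. The one-sided forms are a module over the smooth functions. Only the values of $\beta$ at points of $M'$ matter. Since $\rho^\nu(f)$ is negligible, Lemma~\ref{dy}(d) shows that $d\rho^\nu$ is one-sided. By \eqref{real},
\begin{equation}\label{conj}
\text{if $\nu>n$ and $\om^\nu$ is one-sided, then so is $\ov{\om^\nu}$.}
\end{equation}

\begin{prop}\label{main}
Suppose that the forms
\begin{equation}\label{forms}
\om^1,\dots,\om^N,\qquad\sum_{l\leq n}\la^\nu_{k\ov l}\,\ov{\om^l}\quad(k\leq n<\nu)
\end{equation}
are one-sided. Then $\|\Delta_jf\|_j\leq Cj^{-1/2}E_j$ for $j\geq1$.
\end{prop}

\begin{proof}
Every symbol is the sum of one supported off $\Gamma$ and one supported off $-\Gamma$. Since $f$ is real, complex conjugation of $Q_jf$ interchanges these two kinds. So if $\beta$ and $\ov\beta$ are both one-sided, then \eqref{one} holds for all dyadic multipliers. By \eqref{real} and \eqref{conj}, this applies to $\om^\nu$ and to $\sum_{k\leq n}\la^\nu_{k\ov l}\om^k$, for $l\leq n<\nu$.

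Let $X^k=\chi\,\om^k(F)\Delta_jf$ and $X=(X^1,\dots,X^n)$. We use \eqref{one} for the multipliers $\Delta_j$ and $2^{-j}\pd_r\Delta_j$. Together with \eqref{crj}, this gives
\begin{gather*}
\sum_{\nu>n}\|X^\nu\|_j+\|\la(F)X\|_j\leq C2^{-j}E_j,\\
\|\nabla(\la(F)X)\|_j+\sum_a\|Y_aX\|_j+\|X\|_j\leq CE_j.
\end{gather*}
Apply Lemma~\ref{mkh} to $X\circ F^{-1}$ with $t=2j\kappa\log2$. By \eqref{mu}, the weight $e^{t\var\circ F}$ is a constant multiple of $2^{2j\mu}$ on $\supp\chi$. Since $F$ is bi-Lipschitz, its Jacobian is bounded above and below, and the chain rule holds almost everywhere. Moreover, each $\ov L_l$ is a combination of the $dF(Y_a)$ with bounded coefficients. We conclude that $j\|X\|_j^2\leq CE_j^2$.

Finally, $\Delta_jf$ is real, so $|\chi\Delta_jf|\leq C\sum_{k\leq N}|X^k|$. Now \eqref{out} completes the proof.
\end{proof}

\section{Proof of the integrable results}\label{sec4}

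We write $WF_0$ for the fiber of the wave front set over $0$. The first lemma is the Fourier transform argument of~\cite[section~5]{BGR}, in the form that we need.

\begin{lemma}\label{wf}
Let $e\in\rr^m$. Let $g(x,y)$ be bounded and smooth for $x$ near $0$ and $0<y\leq y_0$. Suppose that $(\pd_y-ie\cdot\pd_x)g=O(y^K)$ for every $K$, and that $g(\cdot,y)\to g_0$ almost everywhere as $y\to0$. Then $WF_0(g_0)\subset\{\xi\colon e\cdot\xi\geq0\}$.
\end{lemma}

\begin{proof}
For a test function $\vartheta$ with small support, put $\vartheta_y=\sum_{l\leq K}(iye\cdot\pd_x)^l\vartheta/l!$. Let
$$
G(\xi,y)=e^{ye\cdot\xi}\int\vartheta_y(x)g(x,y)e^{-ix\cdot\xi}\,dx.
$$
Then $|\pd_yG|\leq Cy^Ke^{ye\cdot\xi}$. Integration over $(0,y_0)$ gives $|\widehat{\vartheta g_0}(\xi)|\leq C|e\cdot\xi|^{-K}$ when $e\cdot\xi\leq-1$.
\end{proof}

Assume (I), and let $\Gamma_0$ be the cone given there. Choose linear coordinates $w=(w',w'')\in\cc^n\times\cc^{N-n}$ with $T_0M'=\{\IM w''=0\}$. Take $\om^k=dw_k$ for $k\leq n$. Then
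$$
L_k=\pd_{w_k}+\sum_{\nu>n}s_k^\nu\pd_{w_\nu},\qquad k\leq n.
$$
The smooth matrix $s$ gives the slopes of the complex tangent spaces of $M'$.

\begin{lemma}\label{slope}
We have $WF_0(s\circ F)\subset\Gamma_0$.
\end{lemma}

\begin{proof}
Let $A$ and $B$ be the matrices with rows $\ov Y_a(w'\circ F)$ and $\ov Y_a(w''\circ F)$. They are bounded, and their wave front sets at $0$ lie in $\Gamma_0$. Almost everywhere, the vectors $dF(\ov Y_a)$ form a basis of the span of $L_1,\dots,L_n$. Hence $s\circ F=A^{-1}B$.

Fix $e$ with $e\cdot\xi>0$ on $\Gamma_0\setminus\{0\}$. Multiply $A,B$ by a cutoff function which equals $1$ near $0$. For some $c>0$, we can arrange that their Fourier transforms decay rapidly where $e\cdot\xi\leq2c|\xi|$. Choose a symbol $\gamma(\xi)$ of order zero which equals $1$ if $|\xi|\leq1$ or $e\cdot\xi\geq2c|\xi|$, and which vanishes if $|\xi|\geq2$ and $e\cdot\xi\leq c|\xi|$. Then $h(\xi)=e^{-e\cdot\xi}\gamma(\xi)$ is a Schwartz function with $h(0)=1$.

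The matrices $A_y=h(yD)A$ and $B_y=h(yD)B$ are uniformly bounded, and they tend to $A,B$ almost everywhere. The operator $(\pd_y-ie\cdot\pd_x)h(yD)$ has the symbol $e^{-ye\cdot\xi}\,\xi\cdot(\nabla\gamma)(y\xi)$. This symbol is $O(|\xi|)$, and it is supported where $|\xi|\geq1/y$ and $e\cdot\xi\leq2c|\xi|$. So $A_y$ and $B_y$ satisfy the hypotheses of Lemma~\ref{wf}.

We claim that $|\det A_y(x)|$ is bounded below for small $x$ and $y$. Let $x_j\to0$ and $y_j\to0^+$. After passing to a subsequence, the maps
$$
F_j(x)=y_j^{-1}\bigl(F(x_j+y_jx)-F(x_j)\bigr)
$$
converge locally uniformly to a bi-Lipschitz map $F_\infty\colon\rr^m\to T_0M'$. Their derivatives converge weakly, so $Y_a(0)F_\infty=0$. Thus $F_\infty$ is holomorphic on each translate of the complex tangent space $H$ of $M$ at $0$. By Liouville's theorem it is affine on each translate. Since $F_\infty(x+v)-F_\infty(x'+v)$ is bounded for $v\in H$, all these affine maps have the same linear part.

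This linear part is injective, and its range is a complex subspace of $T_0M'$ of dimension $n$. So the range is $\cc^n\times\{0\}$. Therefore $A(x_j+y_j\,\cdot)$ converges weak-$*$ in $L^\infty$ to a constant invertible matrix. Then $A_{y_j}(x_j)$ converges to the same matrix, and the claim follows.

We can now apply Lemma~\ref{wf} to $A_y^{-1}B_y$. It gives $WF_0(s\circ F)\subset\{e\cdot\xi\geq0\}$. The intersection of these half-spaces over all admissible $e$ is $\Gamma_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmloc} in case {\rm(I)}]
Let $\Gamma$ be a closed conic neighborhood of $\Gamma_0\setminus\{0\}$ with $\Gamma\cap(-\Gamma)=\{0\}$. By Lemma~\ref{slope}, we can choose $\supp\chi_0$ so small that the Fourier transforms of $w_k\circ f$ and $\chi_0\,s\circ F$ decay rapidly off $\Gamma$. Take $E_j=[f]_j$. By Lemma~\ref{dy}(d) and \eqref{negl}, the forms $dw_k$ and $ds_k^\nu$ are one-sided. Hence all $\om^k$ are one-sided. By \eqref{conj}, so are the $\ov{\om^\nu}$ with $\nu>n$.

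Modulo these forms, $ds_k^\nu$ equals $\sum_{l\leq n}(\ov L_ls_k^\nu)\,\ov{\om^l}$. On the other hand,
$$
\la^\nu_{k\ov l}=-\om^\nu([L_k,\ov L_l])=i\sum_{\nu'>n}\frac{\pd\rho^\nu}{\pd w_{\nu'}}\,\ov L_ls_k^{\nu'},\qquad k,l\leq n.
$$
Thus all forms in \eqref{forms} are one-sided. Proposition~\ref{main} gives $\|\Delta_jf\|_j\leq Cj^{-1/2}[f]_j$, and Lemma~\ref{boot} applies to $f$. Since $\kappa$ is arbitrary, all derivatives of $F$ are in $L^2$ on a fixed neighborhood of $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmcr}]
A CR submanifold is locally CR diffeomorphic to a generic submanifold of some $\cc^N$. A smooth CR map on a generic submanifold has a local smooth extension whose $\ov\pd$ vanishes to infinite order on it. For these facts see~\cite[Chapter~I]{BER}.

We first check the wave front condition at $p\in M$. Regard $M$ as a generic submanifold $\{r=0\}$ of $\cc^N$. Tumanov's theorem~\cite{Tu1} says that, at a minimal point, the continuous CR functions on a given neighborhood extend holomorphically to a common wedge $\{r\in K\}$ near the point, continuously up to the edge. Here $K$ is a nonempty open cone in $\rr^{N-n}$.

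Let $\iota\colon\rr^m\to M$ be a local parametrization with $\iota(0)=p$. Extend it to $\cc^m$ so that $\ov\pd\iota$ vanishes to infinite order on $\rr^m$. The vectors $e$ with $dr(i\,d\iota_0e)\in K$ form a nonempty open cone. For such $e$, the point $\iota(x+iye)$ lies in the wedge at distance at least $y/C$ from its boundary. Thus $|dF|\leq C/y$ there, and Lemma~\ref{wf} applies to $F(\iota(x+iye))$. So the wave front sets of the components of $F$ lie in the dual of a nonempty open cone. This dual cone is closed and convex, and it contains no line.

Let $\var$ be strictly plurisubharmonic on the Stein manifold containing $M'$. If $S\neq\emptyset$, choose $p\in S$ which maximizes $\var\circ F$ on $S$. Let $\jmath$ be a CR diffeomorphism from a generic submanifold of $\cc^N$ onto a neighborhood of $F(p)$ in $M'$, extended as in the first paragraph. For a nonzero $(1,0)$ vector $v$ tangent to that submanifold, $\mathcal L(\var\circ\jmath)(v)=\mathcal L\var(d\jmath\,v)>0$. Theorem~\ref{thmloc}, applied to $\jmath^{-1}\circ F$, gives $p\notin S$. This contradiction shows that $F$ is smooth. Being bi-Lipschitz, it is a diffeomorphism.
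\end{proof}

\section{Proof of the almost complex result}\label{sec5}

Assume (II), so that $N=n+1$. Holomorphic coordinates are no longer available, and one-sidedness has to be derived from the equations in $\Om$. In Step~0 we find an equation for the slopes. Step~1 gives linear estimates on a half-space. Steps~2 and~3 show that the forms \eqref{forms} are one-sided, and Step~4 concludes the proof.

\medskip
\noindent{\bf Step 0. Approximate holomorphic half-discs and the slope equation.}

Let $J$ be the structure on the source. A function is called {\it flat} if it is smooth up to $M$ and vanishes there to infinite order. Choose the coordinates on $M$ so that $J\pd_{x_m}$ is transversal to $M$ and points into $\Om$. We solve $\pd_y\Phi=J(\Phi)\pd_{x_m}\Phi$ as a formal power series in $y$, starting from the parametrization of $M$, and apply Borel's theorem (compare~\cite[Lemma~3.3]{BGR}). This gives coordinates $(x,y)$ in which $\Om=\{y>0\}$ and
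$$
\ov Z=\pd_{x_m}+i\pd_y
$$
differs from the $(0,1)$ field $\ov Z_0=\pd_{x_m}+iJ\pd_{x_m}$ by a flat field.

Extend the $Y_a$ to $(0,1)$ fields tangent to the hypersurfaces $y=\text{const}$. Then \eqref{cr} holds for $y\geq0$, and $\om^k(F)\ov Z_0F=0$. The last equation expresses $\pd_yF$ as a smooth function of $(x,y,F,\nabla_xF)$.

Let $W_1,\dots,W_N$ be a smooth basis of $(1,0)$ fields, and let $P=(F^*\om^k(W_l))$. The identity $dF^*\om^k=F^*d\om^k$ shows that each $\ov W_hP$ is a smooth function of $(x,y,F,P)$. This is an elliptic system. By the interior Schauder estimates, $F$ is smooth for $y>0$, and each of its derivatives is bounded by a power of $1/y$. Consequently a flat function remains flat when multiplied by a smooth function of $(x,y,F,dF)$, or by a derivative of one.

Choose a smooth $(1,0)$-form $\zeta$ which agrees along $M$ with the $(1,0)$ part of $dy$, and for which all $d\zeta(\ov Z_0,W_l)$ are flat. These conditions determine the Taylor series of $\zeta$ in $y$, so $\zeta$ exists by Borel's theorem. Write
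$$
\zeta=\sum_{k\leq N}\tau_kF^*\om^k .
$$
On $M$, the differential $dF$ preserves complex tangent spaces. Hence $\tau_1=\dots=\tau_n=0$ and $\tau_N\neq0$ on $M$. Near $0$ put $\sigma_k=\tau_k/\tau_N$ and $\sigma=(\sigma_1,\dots,\sigma_n)$. Then $\sigma$ is a smooth function of $(x,y,F,\nabla_xF)$, and $\sigma=0$ on $M$.

For a $(0,1)$ field $\ov W$, we evaluate $d\zeta$ on the pair $\ov W$, $dF^{-1}L_k$ and get
$$
\ov W\tau_k=\sum_{h,l\leq N}\tau_h\la^h_{k\ov l}(F)\,\ov{\om^l}(\ov WF)+d\zeta(\ov W,dF^{-1}L_k).
$$
Thus $\ov W\sigma$ is also a smooth function of $(x,y,F,\nabla_xF)$. For $\ov W=\ov Z_0$ the last term is flat. On $X'\times\cc^n$ define the forms
\begin{equation}\label{beta}
\beta_k=d\sigma_k-\sum_{h,l\leq N}\sigma_h\bigl(\la^h_{k\ov l}-\sigma_k\la^h_{N\ov l}\bigr)\ov{\om^l},\qquad k\leq n,
\end{equation}
where $\sigma_N=1$. We have shown that
\begin{equation}\label{lift}
\beta(F,\sigma)\,\ov Z(F,\sigma)\ \text{ is flat, for }\ \beta=\om^1,\dots,\om^N,\beta_1,\dots,\beta_n.
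\end{equation}

We now take $\chi_0$ to be a cutoff function of $(x,y)$, equal to $1$ near $\supp\chi\times\{0\}$. The exponent $\mu$ depends on $x$ only. Negligible functions on the closed half-space are defined as before, and they satisfy \eqref{negl} uniformly in $y$. Estimate \eqref{crj} holds uniformly on each hypersurface $y=\text{const}$. For a function $V(x,y)$ put
$$
|V|_j=\sup_{y\geq0}\|V(\cdot,y)\|_j .
$$

\medskip
\noindent{\bf Step 1. Linear estimates on the half-space.}

At $0$, the real and imaginary parts of the $Y_a$ span $\rr^m$ together with $\pd_{x_m}$. If the supports are small, we may therefore assume that, for some $c>0$, the symbols of the $Y_a$ have no common zero $\xi\neq0$ with $|\xi_m|\leq2c|\xi|$. We say that a dyadic multiplier has type $+$, $-$ or $0$ if its symbol is supported in
$$
\{\xi_m>0\},\qquad\{\xi_m<0\},\qquad\text{or}\qquad\{|\xi_m|<2c|\xi|\},
$$
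respectively. Every dyadic multiplier is a sum of multipliers of these types. Let $\Gamma=\{\xi_m\geq c|\xi|\}$. Types $-$ and $0$ suffice for a symbol supported off $\Gamma$.

Let $V$ be continuous for $y\geq0$, smooth for $y>0$, and zero for large $y$. Assume that $V$, $\ov ZV$ and $Y_aV$ are bounded and decay rapidly in $x$. We claim that, for $k\geq j$,
\begin{align}
|Q_kV|_j&\leq C\|V(\cdot,0)\|_j+C2^{-k}|\ov ZV|_j&&\text{(type $+$)},\label{t+}\\
|Q_kV|_j&\leq C2^{-k}|\ov ZV|_j&&\text{(type $-$)},\label{t-}\\
|Q_kV|_j&\leq C2^{-k}\Bigl(\sum_a|Y_aV|_j+|V|_j\Bigr)&&\text{(type $0$)}.\label{t0}
\end{align}
Indeed, let $G=\ov ZV$. Taking the Fourier transform in $x$ gives
\begin{align*}
\hat V(\xi,y)&=e^{-y\xi_m}\hat V(\xi,0)-i\int_0^ye^{-(y-y')\xi_m}\hat G(\xi,y')\,dy'\\
&=i\int_y^\infty e^{-(y-y')\xi_m}\hat G(\xi,y')\,dy'.
\end{align*}
Use the first formula for type $+$ and the second for type $-$. In either case, the operator with symbol $e^{-(y-y')\xi_m}\psi(2^{-k}\xi)$ has norm at most $C\exp(-2^k|y-y'|/C)$, by Lemma~\ref{dy}(a). This proves \eqref{t+} and \eqref{t-}.

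For type $0$, write $\psi(\xi)=\sum_{a,r}\psi_a(x,y,\xi)\,ib_{ar}(x,y)\xi_r$, with $\psi_a$ smooth and compactly supported in $\xi$. Then
$$
Q_kV=2^{-k}\sum_{a,r}b_{ar}\,\psi_a(x,y,2^{-k}D)\,\pd_rV.
$$
Move $b_{ar}$ under the integral sign, and integrate by parts in the resulting commutator. Lemma~\ref{dy}(a) gives \eqref{t0}. The same proofs yield \eqref{t+}--\eqref{t0} with all norms replaced by supremum norms.

\medskip
\noindent{\bf Step 2. The slopes are as regular as the map.}

Let $U=(f,\nabla_xf)$, which is of class $\mathcal C^\alpha$. Define
$$
E_j=1+\max_{0\leq k\leq j}2^{-k}|U-S_kU|_k .
$$
This is the supremum over $y$ of $[U(\cdot,y)]_j$, formed with the exponent $\mu-1$. Suppose that $G$ has compact support and is the sum of a smooth function of $(x,y,U)$ and a negligible function. Lemma~\ref{dy} for the exponent $\mu-1$ gives
\begin{equation}\label{G}
|G-S_jG|_j+|Q_jG|_j\leq C2^jE_j.
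\end{equation}
Also, $f-S_jf=2^{-j}\sum_rT_r(\pd_rf-S_{j-1}\pd_rf)$ with $T_r$ as in Lemma~\ref{dy}(a). So $\sup_y[f]_j\leq CE_j$.

Let $v=\chi_0\sigma$. We claim that
\begin{equation}\label{v}
\sup_y\,[v]_j\leq CE_j,\qquad\text{and $v$ is Lipschitz in $x$, uniformly in $y$.}
\end{equation}
By Step~0, the functions $v$, $\ov Zv$, $Y_av$ are of class $\mathcal C^\alpha$ and satisfy \eqref{G}. Put $V=v-S_jv$. Then $V(\cdot,0)=0$, and
$$
\ov ZV=(1-S_j)\ov Zv,\qquad Y_aV=(1-S_j)Y_av+\sum_r[S_j,b_{ar}]\pd_rv.
$$
In the commutator, split $v$ into $v-S_{j-3}v$ and $S_{j-3}v$. Lemma~\ref{dy}(a) applies to the first part. For the second we may replace $b_{ar}$ by $b_{ar}-S_{j-3}b_{ar}$, so its contribution decays faster than any power of $2^{-j}$. Hence $V$, $\ov ZV$, $Y_aV$ are $O(2^jE_j)$ in the norm $|\cdot|_j$, and $O(2^{-j\alpha})$ in the supremum norm.

For $k\geq j+2$ we have $\Delta_kv=\Delta_kV$. So Step~1 gives
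$$
|\Delta_kv|_j\leq C2^{j-k}E_j\quad(k\geq j+2),\qquad\sup|\Delta_{j+2}v|\leq C2^{-j(1+\alpha)}.
$$
Summing the first estimate over $k$ proves the first part of \eqref{v}. The second estimate proves the second part.

\medskip
\noindent{\bf Step 3. One-sided forms.}

Let $u=(f,v)$, and let $\beta$ be one of the forms in \eqref{lift}. For a dyadic multiplier $Q_j$ put $X=\beta(u)Q_ju$. Then
$$
\ov ZX=Q_j\bigl(\beta(u)\ov Zu\bigr)-[Q_j,\beta(u)]\ov Zu+\bigl(\ov Z\beta(u)\bigr)Q_ju.
$$
The function $\beta(u)\ov Zu$ is negligible by \eqref{lift}. The commutator is $O(E_j)$, by Lemma~\ref{dy}(b), (c), by \eqref{v}, and by \eqref{G} with $G=\ov Zu$. The coefficients of $\beta$ are holomorphic in $\sigma$, so $\ov Z\beta(u)$ is bounded. Therefore $|\ov ZX|_j+|X|_j\leq CE_j$. If $\beta=\om^k$, then also $|Y_aX|_j\leq CE_j$ by \eqref{crj}.

Suppose that $Q_j$ has one of the three types. Choose $\tilde Q_j$ of the same type with $\tilde Q_jQ_j=Q_j$. By Lemma~\ref{dy}(a),
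$$
|X-\tilde Q_jX|_j=|[\tilde Q_j,\beta(u)]Q_ju|_j\leq C2^{-j}E_j.
$$
Applying Step~1 to $\tilde Q_jX$, we obtain
\begin{align}
|\om^k(f)Q_jf|_j&\leq C2^{-j}E_j&&\text{(types $-$ and $0$)},\label{a}\\
|\om^k(f)Q_jf|_j&\leq C\|Q_jf(\cdot,0)\|_j+C2^{-j}E_j&&\text{(type $+$)},\label{b}\\
|\beta_k(u)Q_ju|_j&\leq C2^{-j}E_j&&\text{(type $-$)}.\label{c}
\end{align}
By \eqref{a}, all $\om^k$ are one-sided. Since $v=0$ for $y=0$, estimate \eqref{c} and formula \eqref{beta} show that the form $\sum_{l\leq N}\la^N_{k\ov l}\,\ov{\om^l}$ satisfies \eqref{one} for type $-$. Type $0$ is preserved by conjugation, so by \eqref{a} this form satisfies \eqref{one} for type $0$ as well. Thus it is one-sided. By \eqref{conj} we may drop the term $l=N$. Hence all forms in \eqref{forms} are one-sided.

\medskip
\noindent{\bf Step 4. Smoothness up to the boundary.}

Proposition~\ref{main} now gives $\|\Delta_jf(\cdot,0)\|_j\leq Cj^{-1/2}E_j$. Split $\Delta_j$ into the three types by a partition of unity, and use \eqref{a} and \eqref{b}. Since $\Delta_jf$ is real, we get $|\Delta_jf|_j\leq Cj^{-1/2}E_j$. Hence
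$$
2^{-j}|\Delta_jU|_j\leq Cj^{-1/2}E_j.
$$
This is the hypothesis of Lemma~\ref{boot} for the family $U(\cdot,y)$ and the exponent $\mu-1$. Since $\kappa$ is arbitrary, all $x$-derivatives of $F$ are bounded near $0$, uniformly in $y$. The equation for $\pd_yF$ then shows inductively that all derivatives of $F$ are bounded near $0$. This completes the proofs of Theorems~\ref{thmloc} and~\ref{thmac}.\qed

\medskip
We end with two examples on the hypotheses.

\begin{exmp}\label{ex1}
Let $B$ be the unit ball in $\cc^2$, let $T$ be an elliptic curve, and let $k\geq2$ be an integer. The map
$$
F(z,\zeta)=\bigl(z,\ \zeta+(1-z_1)^{k+1/2}\bigr)
$$
is an automorphism of $B\times T$ and a $\mathcal C^k$ diffeomorphism of its closure. It is not smooth. The boundary $\pd B\times T$ is compact and minimal. So the plurisubharmonic function is needed in Theorem~\ref{thmac}, and Theorem~\ref{thmcr} fails in general complex manifolds, however large $k$ is. The singular set is the complex curve $\{(1,0)\}\times T$, in agreement with Theorem~\ref{thmloc}. Replacing $T$ by $\cc$ shows that compactness is needed.
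\end{exmp}

\begin{exmp}\label{ex2}
The compact generic submanifold $\pd B\times S^1$ of $\cc^3$ is nowhere minimal. For every $\mathcal C^k$ diffeomorphism $h$ of $S^1$, the map $(z,\zeta)\mapsto(z,h(\zeta))$ is a CR diffeomorphism of class $\mathcal C^k$. Thus Theorem~\ref{thmcr} fails without minimality.
\end{exmp}

\end{document}
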